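\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem*{thmnonum}{Theorem}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rema}[theo]{Remark}

\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\SO}{SO}
\newcommand{\Sc}{\mathrm{S}^1}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Nondiscrete groups acting on the circle]
{Closures and rotation numbers of nondiscrete groups acting on the circle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
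Let $\Gamma$ be a group of orientation-preserving real analytic
diffeomorphisms of the circle without finite orbit. We prove that if
$\Gamma$ is nondiscrete for the $C^0$-topology, even locally, then it has
infinitely many rotation numbers. These include all rational numbers
unless $\Gamma$ is topologically conjugate into a finite cover of
$\PSL(2,\R)$. The proof goes through the classification of the closed
groups of circle homeomorphisms without countable orbit, which answers a
question of Ghys.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Homeo_+(\Sc)$ be the group of orientation-preserving homeomorphisms
of the circle $\Sc=\R/\Z$, with the $C^0$-topology. Poincar\'e's rotation
number is a continuous function $\rho\colon\Homeo_+(\Sc)\to\R/\Z$ which is
constant on conjugacy classes. If a subgroup $\Gamma$ has an orbit with $q$
points, then $\rho(\Gamma)$ lies in $\frac1q\Z/\Z$. The modular group shows
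that $\rho(\Gamma)$ can be finite although all orbits are infinite. By a
theorem of T.~J{\o}rgensen \cite{Jo}, such examples inside $\PSL(2,\R)$ are
necessarily discrete.

Y.~Matsuda carried this over to the group $\Diff^\omega_+(\Sc)$ of
orientation-preserving real analytic diffeomorphisms. Call a subgroup
\emph{locally $C^r$-nondiscrete} if some sequence of its nontrivial elements
converges to the identity in the $C^r$-topology on a nonempty open interval.
His result reads as follows (see Theorem 1.2 and Propositions 2.4 and 4.1 of
\cite{Mat}).

\begin{thmnonum}[Matsuda]
A locally $C^1$-nondiscrete subgroup $\Gamma$ of $\Diff^\omega_+(\Sc)$ has a
finite orbit if and only if $\rho(\Gamma)$ is finite.
\end{thmnonum}

In the other direction, S.~Alvarez et al.\ \cite{ABF} showed that
$\rho(\Gamma)$ is finite when $\Gamma$ is finitely generated, virtually free
and locally $C^1$-discrete. Matsuda uses the control on derivatives to
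produce local flows in the closure of $\Gamma$, by the method of I.~Nakai
\cite{Nak} and J.~Rebelo \cite{Re}. With such flows, Rebelo and R.~Silva
\cite{RS} had obtained an analogue of Lie's classification for certain
nondiscrete subgroups of $\Diff^\omega_+(\Sc)$.

We remove the assumption on derivatives, and we determine the closure of the
group. For $k\ge1$, let $\Homeo_k(\Sc)$ be the centralizer in
$\Homeo_+(\Sc)$ of the rotation by $1/k$. Let $\PSL_k(2,\R)$ be the group of
all lifts of elements of $\PSL(2,\R)$ to the $k$-fold cover of the circle,
and let $\SO(2)$ be the group of rotations. Closures and conjugacies are
always taken in $\Homeo_+(\Sc)$.

\begin{theo}\label{t:analytic}
Let $\Gamma$ be a locally $C^0$-nondiscrete subgroup of
$\Diff^\omega_+(\Sc)$. Then exactly one of the following holds.
\begin{enumerate}
\item $\Gamma$ has a finite orbit, and $\rho(\Gamma)$ is finite.
\item $\Gamma$ is conjugate to a dense subgroup of $\SO(2)$ or of some
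$\PSL_k(2,\R)$, and $\rho(\Gamma)$ is infinite.
\item $\Gamma$ is conjugate to a dense subgroup of some $\Homeo_k(\Sc)$, and
$\rho(\Gamma)$ contains $\Q/\Z$.
\end{enumerate}
In particular, $\rho(\Gamma)$ is finite if and only if $\Gamma$ has a finite
orbit.
\end{theo}

We deduce this from a statement which involves no differentiability.
\'E.~Ghys asked whether the three families above exhaust, up to conjugacy,
the closed transitive subgroups of $\Homeo_+(\Sc)$ (see Section 4 of
\cite{Gh}). J.~Giblin and V.~Markovic proved that they do under an
additional hypothesis (see Theorem 1.2 of \cite{GM}).

\begin{thmnonum}[Giblin--Markovic]
A closed transitive subgroup of $\Homeo_+(\Sc)$ which contains a nonconstant
continuous path is conjugate to $\SO(2)$, $\PSL_k(2,\R)$ or $\Homeo_k(\Sc)$
for some $k\ge1$.
\end{thmnonum}

C.~Bonatti, J.~Carnevale and M.~Triestino \cite{BCT} found such a path in
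the closure of a locally $C^0$-nondiscrete group without invariant
probability measure, provided that the number of fixed points of its
nontrivial elements is uniformly bounded. We prove the following for
arbitrary groups.

\begin{theo}\label{t:closure}
Let $\Gamma$ be any subgroup of $\Homeo_+(\Sc)$. Then exactly one of the
following holds.
\begin{enumerate}
\item The stabilizer of some point of the circle is open in $\Gamma$.
\item The closure of $\Gamma$ is conjugate to $\SO(2)$, $\PSL_k(2,\R)$ or
$\Homeo_k(\Sc)$ for some $k\ge1$.
\end{enumerate}
\end{theo}

This answers the question of Ghys, and it gives a form of J{\o}rgensen's
criterion for homeomorphisms.

\begin{coro}\label{c:ghys}
A closed subgroup of $\Homeo_+(\Sc)$ which is transitive, or merely has only
uncountable orbits, is conjugate to $\SO(2)$, $\PSL_k(2,\R)$ or
$\Homeo_k(\Sc)$ for some $k\ge1$.
\end{coro}

\begin{coro}\label{c:finite}
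Let $\Gamma$ be a subgroup of $\Homeo_+(\Sc)$ such that $\rho(\Gamma)$ is
finite. Then all elements of $\Gamma$ close enough to the identity have a
common fixed point. If moreover every point stabilizer is cyclic, then
$\Gamma$ is discrete.
\end{coro}

Matsuda also asked whether a finitely generated, locally $C^1$-nondiscrete
subgroup of $\Diff^\omega_+(\Sc)$ without invariant probability measure must
contain an element with irrational rotation number. We do not settle this
question. Theorem~\ref{t:analytic} reduces it to the groups of case (3) (see
Remark~\ref{r:irrational}).

The main new step is in Section 2. We show there that the orbit maps of a
closed group are open, away from the closure of the set of points with open
stabilizer. This takes the place of the local flows. In Section 3 we study
what happens when the small elements fixing one point are forced to fix
another. In Section 4 we use these two tools to construct a continuous path,
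and thus prove Theorem~\ref{t:closure} and its corollaries. The scheme of
that section, which is to divide by a finite centralizer and then to fix
points one after another, is borrowed from \cite{GM}. Real analyticity
appears only in Section 5, where we prove Theorem~\ref{t:analytic}.

\section{Orbits of closed groups of homeomorphisms of the circle}

Let $d$ be the usual distance on the circle, and put
$\|g\|=\max_x d(gx,x)$ for $g\in\Homeo_+(\Sc)$. Then $\|g^{-1}\|=\|g\|$ and
$\|gh\|\le\|g\|+\|h\|$. The topology of $\Homeo_+(\Sc)$ coincides with that
of pointwise convergence. It is separable, and it is induced by the complete
metric
\[
\delta(g,h)=\max_x d(gx,hx)+\max_x d(g^{-1}x,h^{-1}x).
\]
For a subgroup $L$, we write $L_x$ for the stabilizer of a point $x$, and we
put
\[
L(\eps)=\{g\in L\mid \|g\|<\eps\},\qquad
F(L)=\{x\in\Sc\mid L_x\text{ is open in }L\}.
\]
Thus $x\in F(L)$ if and only if some $L(\eps)$ fixes $x$. Since $L(\eps)$ is
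dense in $\overline L(\eps)$, we have $F(\overline L)=F(L)$. The aim of this
section is the following proposition.

\begin{prop}\label{p:open}
Let $L$ be a closed subgroup of $\Homeo_+(\Sc)$ and let
$x\notin\overline{F(L)}$. Then $L(\eps)x$ is a neighborhood of $x$ for every
$\eps>0$.
\end{prop}

We let $L$ act diagonally on $(\Sc)^N$. For $S\subset\{1,\dots,N\}$ we denote
by $\pi_S$ the projection to $(\Sc)^S$, which is a single point if $S$ is
empty. We write $\pi_1$ for $\pi_{\{1\}}$.

\begin{defi}
A \emph{box} is a product $B=B_1\times\dots\times B_N$ of open intervals of
the circle. A \emph{patch} in $B$ is a nonempty, relatively closed subset
$K$ of $B$ such that $v(K)\cap B\subset K$ for all $v\in L$ close enough to
the identity.
\end{defi}

\begin{lemm}\label{l:patch}
Let $K$ be a patch in a box $B$ with $B_1\cap F(L)=\emptyset$. Then the
closure of $\pi_1(K)$ has nonempty interior.
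\end{lemm}

\begin{proof}
Call $S\subset\{1,\dots,N\}$ \emph{thick} for $K$ if $\pi_S(K)$ has nonempty
interior. The empty set is always thick. Suppose that the lemma fails for
some $N$, and choose a counterexample $(K,B)$ with as few thick sets as
possible. Let $S$ be a maximal thick set for $K$. Since $\pi_1(K)$ is nowhere
dense, $1\notin S$. A patch $K'\subset K$ in a box $B'\subset B$ is again a
counterexample, and its thick sets are thick for $K$. Hence
\begin{equation}\label{e:thick}
\text{$S$ is thick for every patch $K'\subset K$ in a box $B'\subset B$.}
\end{equation}

We first isolate a part of $K$ on which $\pi_S$ is proper. For $j\notin S$,
the set $\pi_{S\cup\{j\}}(K)$ is $\sigma$-compact with empty interior, so it
is meager. By the Kuratowski--Ulam theorem (see Theorem 8.41 of \cite{Ke}),
for all $s\in(\Sc)^S$ outside a meager set, each of the slices
\[
E_j(s)=\{q_j\mid q\in K,\ \pi_S(q)=s\},\qquad j\notin S,
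\]
is meager in the circle. As $S$ is thick, we can choose such an $s$ of the
form $\pi_S(p)$ with $p\in K$. For each $j\notin S$, take a compact interval
$Q_j\subset B_j$ whose interior contains $p_j$ and whose endpoints are not in
$E_j(s)$. For $j=1$, take the endpoints outside $\overline{\pi_1(K)}$. Put
$Q=\prod_{j\notin S}Q_j$. The compact subset $\{s\}\times\partial Q$ of $B$
misses $K$. Hence there is a box $D\ni s$ in $(\Sc)^S$ such that
$\overline D\times Q\subset B$ and
$K\cap(\overline D\times\partial Q)=\emptyset$.

Let $Q'$ be obtained from $Q$ by replacing $Q_1$ with a compact subinterval,
possibly $Q_1$ itself, whose endpoints are outside $\overline{\pi_1(K)}$. Put
$K(Q')=K\cap(D\times Q')$. The set $K\cap(\overline D\times Q')$ is a compact
subset of $\overline D\times\Int Q'$. So there is $\eta>0$ such that
\begin{equation}\label{e:stay}
q\in K(Q'),\quad v\in L(\eta),\quad \pi_S(vq)\in D
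\quad\Longrightarrow\quad vq\in K(Q').
\end{equation}

\medskip\noindent
\textbf{Claim.} The set $C=\pi_S(K(Q'))$ is either empty or equal to $D$.
\medskip

Since $Q'$ is compact, $C$ is closed in $D$. Let $v\in L(\eta)$. Applying
\eqref{e:stay} to $v$ and to $v^{-1}$, we see that a point $t$ of the open
set $D\cap v^{-1}(D)$ lies in $C$ if and only if $vt$ does. The same is then
true of the frontier $\partial C$ of $C$ in $D$. If $\partial C$ were
nonempty, $K\cap(\partial C\times Q')$ would therefore be a patch in the box
$D\times\Int Q'$. Its image under $\pi_S$ is $\partial C$, which has empty
interior, contrary to \eqref{e:thick}. So $\partial C$ is empty, and the
claim follows because $D$ is connected.

Now let $m$ be the maximum of $\pi_1$ on the nonempty compact set
$K\cap(\{s\}\times Q)$, and let $q$ be a point where it is attained. Then $m$
is also the maximum of $\pi_1$ on all of $K(Q)$. Indeed, suppose that
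$q'\in K(Q)$ satisfies $q'_1>m$. Choose $a\notin\overline{\pi_1(K)}$ with
$m<a<q'_1$, and form $Q'$ from the part of $Q_1$ to the right of $a$. Then
$\pi_S(K(Q'))$ is nonempty and does not contain $s$, against the claim.

For all $v\in L$ close enough to the identity, \eqref{e:stay} shows that $vq$
and $v^{-1}q$ lie in $K(Q)$. Hence $vm\le m$ and $v^{-1}m\le m$, that is,
$vm=m$. Thus $m\in B_1\cap F(L)$, a contradiction.
\end{proof}

\begin{lemm}\label{l:almost}
Let $x\notin\overline{F(L)}$. Then $\overline{L(\eps)x}$ is a neighborhood of
$x$ for every $\eps>0$.
\end{lemm}

\begin{proof}
Put $p_j=x+(j-1)/N$ for $1\le j\le N$, and let $B_j$ be the open interval of
length $1/N$ centered at $p_j$. We take $N\ge3$ so large that $3/N<\eps$ and
$B_1\cap F(L)=\emptyset$. If $g\in L$ sends $p=(p_1,\dots,p_N)$ into
$B=\prod B_j$, then $\|g\|\le 3/(2N)<\eps/2$, because $g$ preserves the
cyclic order. Hence the patch $K=B\cap\overline{Lp}$ satisfies
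$\pi_1(K)\subset\overline{L(\eps/2)x}$. By Lemma~\ref{l:patch}, the latter
set has nonempty interior. This interior contains $gx$ for some
$g\in L(\eps/2)$, and we conclude by applying $g^{-1}$.
\end{proof}

It remains to remove the closure. We use the classical successive
approximation argument of open mapping theorems (compare \cite{Ef}).

\begin{proof}[Proof of Proposition~\ref{p:open}]
The set $W=\Sc\setminus\overline{F(L)}$ is open and $L$-invariant. By
Lemma~\ref{l:almost}, it is enough to show that every
$y\in W\cap\overline{L(\eps)x}$ belongs to $L(2\eps)x$. Put $x_i=x$ for even
$i$ and $x_i=y$ for odd $i$. Starting from $g_0=g_1=\id$ and $V_0=L(\eps)$,
we construct elements $g_i\in L$ and identity neighborhoods
$V_i\subset L(2^{-i}\eps)$ such that
\begin{equation}\label{e:bf}
g_{i+1}x_{i+1}\in\overline{V_ig_ix_i}.
\end{equation}
Suppose that $g_i$, $g_{i+1}$ and $V_i$ are given. Choose
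$V_{i+1}\subset L(2^{-i-1}\eps)$ so small that
$\delta(vg_{i+1},g_{i+1})<2^{-i}$ for all $v\in V_{i+1}$. By
Lemma~\ref{l:almost}, the set $\overline{V_{i+1}g_{i+1}x_{i+1}}$ is a
neighborhood of $g_{i+1}x_{i+1}$. By \eqref{e:bf}, it contains $v_ig_ix_i$
for some $v_i\in V_i$. Putting $g_{i+2}=v_ig_i$, we obtain \eqref{e:bf} for
$i+1$.

The sequences $\{g_{2i}\}$ and $\{g_{2i+1}\}$ are Cauchy for $\delta$. As $L$
is closed, they converge to elements $g$ and $h$ of $L$. From \eqref{e:bf} we
get $gx=hy$. Finally $\|h^{-1}g\|\le\sum_{i\ge0}\|v_i\|<2\eps$.
\end{proof}

\section{Point stabilizers and intertwining maps}

In this section $L$ is an arbitrary topological group.

\begin{defi}
An \emph{$L$-line} is a space $J$ homeomorphic to $\R$, with a continuous
action of $L$ by increasing homeomorphisms, such that $Vx$ is a neighborhood
of $x$ for every $x\in J$ and every identity neighborhood $V\subset L$. An
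\emph{intertwiner} is a homeomorphism between two $L$-lines which is
equivariant under some open subgroup of $L$.
\end{defi}

An open subgroup of $L$ has open orbits in an $L$-line, so it acts
transitively.

\begin{prop}\label{p:inter}
Let $J$ and $J'$ be $L$-lines, and let $x\in J$ and $y\in J'$. There exists
an intertwiner $J\to J'$ sending $x$ to $y$ if and only if $L_x\cap L_y$ is
open in $L_x$.
\end{prop}

\begin{proof}
If an intertwiner sends $x$ to $y$ and is equivariant under the open subgroup
$L'$, then $L'\cap L_x$ fixes $y$. This proves one implication.

For the converse, call a map $\psi$ from an open interval $I\subset J$ to
$J'$ \emph{locally equivariant} if for each $z\in I$ we have
$\psi(vz)=v\psi(z)$ for all $v$ in some identity neighborhood, which may
depend on $z$. The sets $Vz$ and $V\psi(z)$ form neighborhood bases at $z$
and $\psi(z)$. So such a map is continuous and open, and hence strictly
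monotone. The set on which two locally equivariant maps agree is open and
closed in the intersection of their domains. Thus, if they agree at one
point, they agree on this whole intersection.

Assume that $L_x\cap L_y$ is open in $L_x$. Choose a symmetric identity
neighborhood $U$ with $U^3\cap L_x\subset L_y$, and an open interval $I$ with
$x\in I\subset Ux$. For $u\in U$ with $ux\in I$, put $\varphi(ux)=uy$. If
$u,u',v\in U$ and $vux=u'x$, then $u'^{-1}vu\in U^3\cap L_x$, so that
$vuy=u'y$. This shows that $\varphi\colon I\to J'$ is well defined and
locally equivariant.

Let $\Phi$ be the union of all locally equivariant maps which send $x$ to
$y$. It is itself such a map. Choose a symmetric identity neighborhood $V$
such that $\Phi(vx)$ is defined and equal to $vy$ for all $v\in V$. For
$v\in V$, the maps $v\Phi v^{-1}$ and $v^{-1}\Phi v$ are locally equivariant
and send $x$ to $y$. So both are restrictions of $\Phi$, and therefore
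$v\Phi v^{-1}=\Phi$. The open subgroup generated by $V$ thus commutes with
$\Phi$ and preserves its domain and its image. Since this subgroup is
transitive on $J$ and on $J'$, the map $\Phi$ is a homeomorphism from $J$
onto $J'$.
\end{proof}

The intertwiners from an $L$-line $J$ to itself form a group $Z(J)$, which is
normalized by the action of $L$.

\begin{lemm}\label{l:Z}
For every $L$-line $J$, one of the following holds.
\begin{enumerate}
\item[(a)] $Z(J)$ is trivial or is generated by a homeomorphism without fixed
point, and it commutes with $L$.
\item[(b)] $Z(J)$ is not cyclic, and $J$ can be identified with $\R$ so that
every element of $L$ which commutes with a nontrivial element of $Z(J)$ acts
as a translation.
\end{enumerate}
\end{lemm}

\begin{proof}
The fixed point set of an element of $Z=Z(J)$ is invariant under an open
subgroup, so it is empty or equal to $J$. Thus $Z$ acts freely, and in
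particular by increasing maps. By H\"older's theorem (see Section 2.2.4 of
\cite{Nav}), there is an injective homomorphism $\tau\colon Z\to\R$ which is
increasing for the pointwise order on $Z$. Conjugation by $g\in L$ preserves
this order. Hence $\tau(g\zeta g^{-1})=\lambda(g)\tau(\zeta)$ for all
$\zeta\in Z$, with a constant $\lambda(g)>0$. If $Z$ is cyclic, this gives
(a).

Otherwise $\tau(Z)$ is dense in $\R$. Fix $x\in J$ and put
\[
h(z)=\sup\{\tau(\zeta)\mid \zeta\in Z,\ \zeta x\le z\}.
\]
The map $h\colon J\to\R$ is nondecreasing and satisfies
$h(\zeta z)=h(z)+\tau(\zeta)$. Its image is dense, so it is continuous and
onto. For $g\in L$, the equality
\[
h(gz)=\lambda(g)h(z)+h(gx)
\]
holds for $z\in Zx$. By monotonicity and the density of $\tau(Z)$, it holds
for all $z\in J$. So $L$ permutes the fibers of $h$, and it does so
transitively. Only countably many fibers can be nondegenerate intervals, so
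none is, and $h$ is a homeomorphism. In the coordinate $h$, the group $L$
acts affinely. If $g$ commutes with a nontrivial element of $Z$, then
$\lambda(g)=1$. This gives (b).
\end{proof}

\section{Proof of Theorem~\ref{t:closure} and its corollaries}

For a finite set $X\subset\Sc$ and a group $G$, we denote by $G_X$ the
pointwise stabilizer of $X$. Note that $X\subset F(G_X)$. We start with the
main case.

\begin{lemm}\label{l:main}
Let $G$ be a closed subgroup of $\Homeo_+(\Sc)$ such that $F(G)=\emptyset$
and $F(G_x)=\{x\}$ for every point $x$. Then $G$ contains a nonconstant
continuous path.
\end{lemm}

\begin{proof}
By Proposition~\ref{p:open}, the orbits of $G$ are open, so $G$ is
transitive. By the same proposition, if $Y$ is a nonempty finite set with
$F(G_Y)=Y$, then each component of $\Sc\setminus Y$ is a $G_Y$-line. Moving
one point at a time, we obtain the following: if $F(G_Y)=Y$ for all sets $Y$
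with fewer than $n$ points, then $G$ is transitive on positively cyclically
ordered $n$-tuples.

If this is so for every $n$, then $G$ is dense in $\Homeo_+(\Sc)$. It is then
equal to $\Homeo_+(\Sc)$, and we are done. Otherwise, let $X$ be a set of
least cardinality $n$ with $F(G_X)\ne X$. Then $n\ge2$, and $G$ is transitive
on positively cyclically ordered $n$-tuples. In particular, some element of
$G$ permutes the points of $X$ cyclically. It normalizes $G_X$, so $F(G_X)$
meets every component of $\Sc\setminus X$.

Choose $x\in X$ and put $Y=X\setminus\{x\}$ and $L=G_Y$, so that $L_x=G_X$.
The components $J_1,\dots,J_{n-1}$ of $\Sc\setminus Y$ are $L$-lines. Let $J$
be the one containing $x$. Proposition~\ref{p:inter} provides an intertwiner
$\Phi_i\colon J\to J_i$ for every $i$. It also gives
\begin{equation}\label{e:orbit}
F(G_X)\cap J=Z(J)x,
\end{equation}
so $Z(J)$ contains an element $\zeta\ne\id$.

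Let us exclude case (a) of Lemma~\ref{l:Z}. In that case $G_X$ fixes the
point $\zeta x$, which is not in $X$. By the transitivity on $n$-tuples, for
every set $X'$ of $n$ points the group $G_{X'}$ then fixes a point in each
component of $\Sc\setminus X'$. Suppose that $g\in G_X$ is nontrivial. Take a
component $I$ of $\Sc\setminus\Fix(g)$, and a set $X'\subset\Fix(g)$ of $n$
points containing both endpoints of $I$. Then $g$ belongs to $G_{X'}$ and has
no fixed point in the component $I$ of $\Sc\setminus X'$, which is absurd. So
$G_X$ is trivial and $F(G_X)=\Sc$. This contradicts \eqref{e:orbit}, since
$Z(J)$ is countable.

We are therefore in case (b). Let $L'$ be an open subgroup of $L$ under which
$\zeta,\Phi_1,\dots,\Phi_{n-1}$ are all equivariant. It acts on $J\cong\R$ by
translations, and transitively. For each $t\in\R$, choose $g_t\in L'$ acting
on $J$ as the translation by $t$. Then $g_t$ fixes $Y$ pointwise, and
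\[
g_t(z)=\Phi_i\bigl(\Phi_i^{-1}(z)+t\bigr)\qquad\text{for }z\in J_i.
\]
Hence $g_t(z)$ is continuous in $t$ for every $z\in\Sc$, and $t\mapsto g_t$
is the required path.
\end{proof}

\begin{prop}\label{p:path}
Let $G$ be a closed subgroup of $\Homeo_+(\Sc)$ with $F(G)=\emptyset$. Then
$G$ is transitive and contains a nonconstant continuous path.
\end{prop}

\begin{proof}
Let $\widetilde G$ be the group of all lifts of elements of $G$ to $\R$, with
the topology of uniform convergence. The projection $\widetilde G\to G$
identifies small identity neighborhoods. By Proposition~\ref{p:open}, $G$ is
transitive and $\R$ is a $\widetilde G$-line. The group $Z=Z(\R)$ contains
$T\colon x\mapsto x+1$, which is a central element of $\widetilde G$.

In case (b) of Lemma~\ref{l:Z}, all of $\widetilde G$ acts by translations in
a suitable coordinate. Being transitive, $G$ is then conjugate to $\SO(2)$.

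In case (a), $Z$ has a generator $\theta$ which commutes with $\widetilde G$
and satisfies $\theta^k=T$ for some $k\ge1$. Let $H$ be the group induced by
$\widetilde G$ on the circle $\R/\langle\theta\rangle$. The group of all its
lifts is $\widetilde H=\bigcup_{j=0}^{k-1}\widetilde G\theta^j$. This group
is closed, so $H$ is closed. Moreover $\widetilde G$ is closed and of finite
index in $\widetilde H$, hence open. Small identity neighborhoods of $G$,
$\widetilde G$ and $H$ are therefore identified. In particular
$F(H)=\emptyset$, and it suffices to find a nonconstant continuous path in
$H$.

Let $x$ be a point of $\R/\langle\theta\rangle$ and let $y\in F(H_x)$. Choose
lifts $\tilde x,\tilde y\in\R$. Every element of $\widetilde G$ which fixes
$\tilde x$ and is close enough to the identity fixes $\tilde y$. By
Proposition~\ref{p:inter} we have $\tilde y\in Z\tilde x$, that is, $y=x$. So
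Lemma~\ref{l:main} applies to $H$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:closure} and Corollary~\ref{c:ghys}]
Let $G$ be the closure of $\Gamma$, so that $F(G)=F(\Gamma)$. If this set is
empty, then Proposition~\ref{p:path} and the theorem of Giblin and Markovic
show that $G$ is conjugate to one of the listed groups. If it contains a
point $x$, then $G_x$ has at most countable index in the separable group $G$.
The orbit $Gx$ is then at most countable, whereas the listed groups are
transitive. Both statements follow.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:finite}]
The listed groups contain all rotations, and $\rho$ is continuous. So
$\rho(\Gamma)$ is dense in $\R/\Z$ in case (2) of Theorem~\ref{t:closure}.
If $\rho(\Gamma)$ is finite, some stabilizer $\Gamma_x$ is therefore open. A
cyclic group of homeomorphisms with a fixed point is discrete. Hence $\Gamma$
is discrete if $\Gamma_x$ is cyclic.
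\end{proof}

\section{Proof of Theorem~\ref{t:analytic}}

We have to rule out open stabilizers. We use two known facts.
\begin{enumerate}
\item[(A)] A locally $C^0$-nondiscrete subgroup of $\Diff^\omega_+(\Sc)$
without finite orbit is minimal, that is, all its orbits are dense. This is a
consequence of a theorem of G.~Hector (see Propositions 2.3 and 3.2 of
\cite{Mat}).
\item[(B)] Let $\Gamma$ be a minimal subgroup of $\Homeo_+(\Sc)$ without
invariant probability measure. Then $\Gamma$ commutes with an element
$\theta\in\Homeo_+(\Sc)$ of finite order with the following property: for
every $x$, each closed interval in $]x,\theta(x)[$ has arbitrarily short
images under $\Gamma$. Here $]x,\theta(x)[$ means $\Sc\setminus\{x\}$ if
$\theta=\id$. This is due to G.~Margulis \cite{Ma} and Ghys \cite{Gh} (see
also Proposition 2.6 of \cite{Mat}).
\end{enumerate}

The first lemma turns elements which are locally small into elements which
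are globally small (compare Lemma 4.5 of \cite{BCT}).

\begin{lemm}\label{l:spread}
Let $\Gamma$ be as in {\rm(B)}, and let $\{g_n\}\subset\Gamma$ converge to
the identity uniformly on an open interval $I$. For every point $p$ and every
$\eps>0$, there is $\gamma\in\Gamma$ such that $\gamma p\in I$ and
$\|\gamma^{-1}g_n\gamma\|<\eps$ for all large $n$.
\end{lemm}

\begin{proof}
Choose $x$ with $p\in\,]x,\theta(x)[$. Take a closed interval
$A\subset\,]x,\theta(x)[$ containing $p$, so large that each component of the
complement of $A^*=\bigcup_j\theta^j(A)$ is shorter than $\eps/2$. By (B),
some sequence of images of $A$ shrinks to a point. By minimality, we then
find $\gamma\in\Gamma$ with $\gamma(A)\subset I$. The elements
$h_n=\gamma^{-1}g_n\gamma$ converge to the identity uniformly on $A$. They
commute with $\theta$, so they do so on $A^*$. As they preserve the cyclic
order, $\limsup\|h_n\|\le\eps/2$.
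\end{proof}

The second lemma is a weak form of the construction of Nakai \cite{Nak} (see
also Proposition 3.7 of \cite{Mat}). We include a short proof.

\begin{lemm}\label{l:nakai}
Let $\Gamma$ be a subgroup of $\Diff^\omega_+(\Sc)$ with a nonabelian
stabilizer $\Gamma_p$. Then there are an open interval $I$ and elements
$g_n\in\Gamma$ which have no fixed point in $I$ and converge to the identity
uniformly on $I$.
\end{lemm}

\begin{proof}
We may assume that $p=0$. Take two noncommuting elements of $\Gamma_p$, and
let $g$ be their commutator. Let $f$ be one of the two for which the
vanishing order $i$ of $f-\id$ at $0$ is least. Their $i$-jets commute, so
\begin{equation}\label{e:order}
|g(y)-y|=o(|f(y)-y|)\qquad\text{as }y\to0.
\end{equation}
After replacing $f$ by $f^{-1}$ if needed, we find $c>0$ such that $f(y)<y$
and $g(y)\ne y$ for $0<y\le c$. Put $I=\,]f^2(c),f(c)[$ and
$g_n=f^{-n}gf^n$. Then $g_n$ has no fixed point in $I$.

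Let $A=[f^3(c),c]$. The lengths of the intervals $f^n(A)$, $n\ge0$, have a
finite sum, and $\log f'$ is Lipschitz. So there is $M$ such that
$(f^n)'(z)\le M(f^n)'(z')$ for all $z,z'\in A$ and $n\ge0$. Let $x\in I$ and
$y=f^n(x)$. If $n$ is large, independently of $x$, then \eqref{e:order} gives
$g(y)\in[f(y),f^{-1}(y)]\subset f^n(A)$. By the mean value theorem,
\[
\frac{|g_n(x)-x|}{|f(x)-x|}\le M\,\frac{|g(y)-y|}{|f(y)-y|},
\]
and the right-hand side tends to zero uniformly in $x$.
\end{proof}

\begin{prop}\label{p:noopen}
Let $\Gamma$ be a locally $C^0$-nondiscrete subgroup of $\Diff^\omega_+(\Sc)$
without finite orbit. Then $F(\Gamma)=\emptyset$.
\end{prop}

\begin{proof}
The group is minimal by (A). If it preserves a probability measure, this
measure has full support and no atom. Then $\Gamma$ is conjugate to a dense
subgroup of $\SO(2)$, and the assertion is clear. So we may assume that
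$\Gamma$ is as in (B). By Lemma~\ref{l:spread}, it is not discrete in
$\Homeo_+(\Sc)$.

Suppose that $\Gamma(\eps)$ fixes a point $p$. We first show that $\Gamma_p$
is not abelian. Being open, it contains an element $f\ne\id$. By analyticity
$\Fix(f)$ is finite, so $f$ moves some point $q$ of the orbit of $p$. The
subgroup $\Gamma_p\cap\Gamma_q$ is also open, and it contains an element
$g\ne\id$. If $f$ commuted with $g$, it would preserve the finite set
$\Fix(g)$. Since it fixes $p\in\Fix(g)$ and preserves the cyclic order, it
would fix $q$. So $f$ and $g$ do not commute.

Now take $I$ and $\{g_n\}$ from Lemma~\ref{l:nakai}, and then $\gamma$ from
Lemma~\ref{l:spread}. For large $n$, the element $\gamma^{-1}g_n\gamma$
belongs to $\Gamma(\eps)$ and moves $p$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:analytic}]
The three cases exclude one another. Indeed, the groups in (2) and (3) have
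no finite orbit, and the closure is locally compact in (2) but not in (3). If
$\Gamma$ has a finite orbit, we are in case (1). Otherwise, by
Proposition~\ref{p:noopen} and Theorem~\ref{t:closure}, a conjugate $\Gamma'$
of $\Gamma$ is dense in $\SO(2)$, $\PSL_k(2,\R)$ or $\Homeo_k(\Sc)$. Then
$\rho(\Gamma)=\rho(\Gamma')$ is dense in $\R/\Z$.

Assume that $\Gamma'$ is dense in $\Homeo_k(\Sc)$, and let $a/b$ be a
rational number with $b\ge1$. Put
\[
\phi(x)=x+\frac{\sin(2\pi kbx)}{4\pi kb},\qquad
\tilde f(x)=\phi(x)+\frac ab.
\]
Then $\tilde f$ is a lift of an element $f$ of $\Homeo_k(\Sc)$, and the
function $\tilde f^b(x)-x-a=\phi^b(x)-x$ takes both signs. Every
$g\in\Gamma'$ close enough to $f$ has a lift $\tilde g$ with the same
property. Hence $\tilde g^b(x)=x+a$ for some $x$, and $\rho(g)=a/b$ modulo
$\Z$. Thus $\rho(\Gamma)$ contains $\Q/\Z$.
\end{proof}

\begin{rema}\label{r:irrational}
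A finitely generated group in case (2) of Theorem~\ref{t:analytic} contains
an element with irrational rotation number. This is clear for $\SO(2)$. For
$\PSL_k(2,\R)$ it follows from Selberg's lemma \cite{Sel}, as noted for $k=1$
in Remark 4.3 of \cite{Mat}: the projection of the group to $\PSL(2,\R)$ has
a torsion-free subgroup of finite index, which is still dense and so contains
an elliptic element of infinite order. Consequently, if $\Gamma$ is a
finitely generated, locally $C^0$-nondiscrete subgroup of
$\Diff^\omega_+(\Sc)$ without finite orbit, then either $\rho(\Gamma)$
contains an irrational number or $\rho(\Gamma)=\Q/\Z$. We do not know whether
the second possibility occurs.
\end{rema}

\begin{rema}
Real analyticity cannot be replaced by smoothness in
Theorem~\ref{t:analytic}. Remark 4.4 of \cite{Mat} describes a nondiscrete
group of $C^\infty$-diffeomorphisms which has no finite orbit and in which
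all rotation numbers vanish. That group preserves a Cantor set, and the
endpoints of the gaps have open stabilizers. By Corollary~\ref{c:finite}, an
open stabilizer is present in every counterexample, whatever its regularity.
\end{rema}

\end{document}
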